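# The normal size of the coefficients of cyclotomic polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A(n)$ be the largest absolute value of a coefficient of the cyclotomic polynomial $\Phi_n$. We give an asymptotic formula for $\log A(n)$, valid for almost all $n$, that depends only on the sizes of the prime factors of $n$. We deduce that $\log A(n)/\log n$ has a continuous, strictly increasing limiting distribution function. We also determine the typical exponent of $A(n)$ when $n$ has a fixed number of prime factors of prescribed sizes. All results are unconditional.

## 1. Introduction

### Previous results

The extremal size of $A(n)$ is well understood. Bateman [2] and Vaughan [17] found the maximal order of $\log\log A(n)$. For $n$ with $k$ odd prime factors, Bateman, Pomerance and Vaughan [3] proved $A(n)\le n^{2^{k-1}/k-1}$. Borsányi [5] proved their conjecture that this is sharp up to a constant depending on $k$, using primes with bounded gaps. Bzdęga [7] proved the sharpness of their finer bound using rapidly growing primes. These constructions use very special $n$.

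Less is known about typical $n$. Erdős conjectured that $A(n)\to\infty$ for almost all $n$. Maier proved this, and obtained the following results.

* If $\varepsilon(n)\to0$, then $A(n)\ge n^{\varepsilon(n)}$ for almost all $n$ [11].
* If $\psi(n)\to\infty$, then $A(n)\le n^{\psi(n)}$ for almost all $n$ [13].
* For every $u$, the set of $n$ with $A(n)\ge n^u$ has positive lower density [12].

To my knowledge these are the best previous results on the normal size of $A(n)$; see the survey [16, §5]. They show that $\log n$ is the right scale for $\log A(n)$. They do not say what determines the ratio, or whether it has a distribution. We answer both questions.

### New results

Write $y_+=\max(y,0)$. Let $\alpha\in[0,\infty)^k$, and put $\alpha(S)=\sum_{i\in S}\alpha_i$. For nonempty $S\subseteq\{1,\dots,k\}$ define
$$\gamma_S(r)=-r-\sum_{R\subseteq S}(-1)^{|S\setminus R|}\,(r-\alpha(R))_+ .\tag{1}$$
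Call a vector $(r_S)_{S\ne\emptyset}$ *admissible* if $0\le r_S\le\alpha(S)$ for all $S$, and every nonempty family $\mathcal B$ of nonempty sets has a member $S_0$ with
$$\sum_{S\in\mathcal B,\ S\neq S_0}r_S\ \le\ \alpha\big((\textstyle\bigcup\mathcal B)\setminus S_0\big).\tag{2}$$
The admissible vectors form a finite union of polytopes. Define
$$\Theta(\alpha)=\max_{(r_S)\text{ admissible}}\ \sum_S\gamma_S(r_S).$$
If $p_1,\dots,p_k$ are the distinct prime factors of $n$, put $\Theta[n]=\Theta(\log p_1,\dots,\log p_k)$.

**Theorem 1.** *As $n\to\infty$ through a set of natural density one,*
$$\log A(n)=\Theta[n]+o(\log n)\qquad\text{and}\qquad \log A(n)\sim\Theta[n].$$

Let $V_1>V_2>\cdots$ have the Poisson–Dirichlet distribution with parameter $1$, and put $\Theta(V)=\lim_{K\to\infty}\Theta(V_1,\dots,V_K)$. We will see that this limit exists and is finite almost surely.

**Theorem 2.** *For every $u\ge0$, the set $\{n:A(n)\le n^u\}$ has natural density*
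$$\mathcal D(u)=\mathbb P\big(\Theta(V)\le u\big).$$
*The function $\mathcal D$ is continuous and strictly increasing on $[0,\infty)$, with $\mathcal D(0)=0$ and $\lim_{u\to\infty}\mathcal D(u)=1$.*

Theorem 2 implies the three theorems of Maier, and its proof does not use them.

**Theorem 3.** *Fix $\alpha_1,\dots,\alpha_k>0$. As $X\to\infty$, all but a proportion $o(1)$ of the tuples of primes $p_i\in(X^{\alpha_i},2X^{\alpha_i}]$ satisfy*
$$A(p_1\cdots p_k)=X^{\Theta(\alpha)+o(1)}.$$
*If $k\le5$, then $\Theta(\alpha)=0$. The numbers $\theta_k=\Theta(1,\dots,1)$, with $k$ entries, satisfy $\theta_6=2$ and $\theta_k\sim 2^{k-1}/\sqrt{2\pi k}$.*

For example, almost all products $n$ of six primes of the same size have $A(n)=n^{1/3+o(1)}$. The extremal order found in [5] is $n^{13/3}$.

### Method

Lower bounds for $A(n)$ usually come from the maximum of $|\Phi_n|$ on the unit circle, at the cost of a factor $n$. We show instead that $A(n)$ is, for almost all $n$, the $L^1$ norm of $\Phi_n$ up to a factor $n^{o(1)}$ (§3).

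The size of $\Phi_n(e^{2\pi is/n})$ is governed by the integers near $s$ that share a large factor with $n$. In the definition of $\Theta$, the set $S$ records the common factor, and $r_S$ measures how close the integer is to $s$. The quantity $\gamma_S(r_S)$ is the resulting gain in size minus the cost in measure. Condition (2) says which of these events can occur together.

The main difficulty is to prove that typical primes allow no further coincidences (§4). This is an integer analogue of the theorem of Brakensiek, Gopi and Makam on generic Reed–Solomon codes [6]. Its proof combines a zero estimate from transcendence theory, a determinant argument in the spirit of the inverse sieve theorems of Helfgott–Venkatesh [9] and Walsh [18], and a partition argument modelled on one of Chen and Zhang [8].

We write $e(x)=e^{2\pi ix}$ and $\log^+y=(\log y)_+$, and $\omega(n)$ for the number of distinct prime factors of $n$. Recall that $A(n)$ depends only on the product of these primes.

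## 2. The function $\Theta$

The function $\Theta$ is symmetric and homogeneous of degree one. It is nonnegative because $\gamma_S(0)=0$. It suffices to check (2) for families contained in the support of $(r_S)$.

**Lemma 4.**

(a) *Suppose $0\le r_S\le\alpha(S)+\varepsilon$, and (2) holds with $\varepsilon$ added to its right side. Then $((r_S-\varepsilon)_+)_S$ is admissible. Consequently $\Theta$ is Lipschitz on $[0,\infty)^k$.*

(b) *The concatenation of two vectors satisfies $\Theta(\alpha,\beta)\ge\Theta(\alpha)+\Theta(\beta)$.*

(c) *The assertions about $\Theta$ and $\theta_k$ at the end of Theorem 3 hold.*

*Proof.* (a) The left side of (2) either becomes zero or drops by at least $\varepsilon$. The last claim follows because (1) is Lipschitz in $(\alpha,r)$.

(b) Combine optimal vectors for $\alpha$ and $\beta$, putting $r_S=0$ when $S$ meets both index sets. If a family has members on both sides, choose $S_0$ as for its members on the $\alpha$ side. By admissibility, its members on the $\beta$ side have $\sum r_S$ at most the $\beta$-weight of their union. So (2) holds.

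(c) We first show that $\gamma_S\le0$ when $|S|\le5$. For $|S|=1$ this is immediate. Otherwise let $a\ge b$ be the two smallest entries indexed by $S$, and let $S'$ consist of the other indices. The function
$$h(y)=y_+-(y-a)_+-(y-b)_++(y-a-b)_+$$
is supported on $[0,a+b]$ and satisfies $0\le h(y)\le\min(b,y_+)$. We have
$$\gamma_S(r)+r=-\sum_{R\subseteq S'}(-1)^{|S'\setminus R|}h(r-\alpha(R)).$$
The terms with a plus sign total at most $r$:

* If $|S'|\le1$, the only possible such term is $h(r)\le r$.
* If $|S'|=2$, they total at most $2\min(b,(r-b)_+)\le r$.
* If $|S'|=3$ and $r\le a+b$, only $h(r)$ survives.
* If $|S'|=3$ and $r>a+b$, they total at most $3\min(b,(r-2b)_+)\le r$.

Now let all $\alpha_i=1$ and $|S|=s\ge2$. Then $\gamma_S$ is linear between consecutive integers. Taking the coefficient of $z^r$ in $(1-z)^s\cdot z/(1-z)^2$ gives
$$\gamma_S(r)=(-1)^{s-r}\binom{s-2}{r-1}-r\qquad(r=0,1,\dots,s).$$
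For $s=6$ the maximum is $2$, so $\theta_6=2$. Using only $S=\{1,\dots,k\}$, with $r=k/2+O(1)$ and $k-r$ even, gives $\theta_k\ge(1+o(1))2^{k-1}/\sqrt{2\pi k}$.

For the upper bound, discard the sets with $r_S\le1$, for which $\gamma_S(r_S)\le0$. By (2), at most $k$ sets remain. Those with $r_S\le k/10$ or $|S|\le9k/10$ contribute $O(1.9^k)$ in total. By (2) for pairs, there is at most one other set. It contributes at most $\max_j\binom{k-2}{j}\sim2^{k-1}/\sqrt{2\pi k}$. ∎

## 3. The height as a mean value

Put $I_\theta(n)=\int_0^1|\Phi_n(e(x))|^\theta\,dx$.

**Lemma 5.** *There is an absolute constant $C$ such that every squarefree $n>1$ satisfies*
$$A(n)\le I_1(n)\le A(n)\,(C\log n)^{2^{\omega(n)}}.$$

*Proof.* The first inequality is the trivial bound for Fourier coefficients. Let $u(y)=|1-e(y)|/(1-e(y))$. Then $|\Phi_n(e(x))|=\Phi_n(e(x))U(x)$ almost everywhere, where
$$U(x)=\prod_{d\mid n}u(dx)^{\mu(n/d)},\qquad u^{-1}=\bar u .$$
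On $(0,1)$ we have $u(y)=ie(-y/2)$, so $\hat u(j)=1/(\pi(j+\frac12))$.

Let $v$ be the Fejér mean of $u$ of order $n^3$. Then $|v|\le1$, $\sum_j|\hat v(j)|\ll\log n$ and $\|u-v\|_2\ll n^{-3/2}$. Form $\tilde U$ from $U$ by replacing $u,\bar u$ with $v,\bar v$. The $\ell^1$ norm of Fourier coefficients is submultiplicative, so
$$\Big|\int_0^1\Phi_n(e(x))\tilde U(x)\,dx\Big|\le A(n)(C'\log n)^{2^{\omega(n)}}.$$
Also $\|U-\tilde U\|_2\ll2^{\omega(n)}n^{-3/2}\le n^{-1/2}$ and $\|\Phi_n\|_2\le A(n)\sqrt n$. By Cauchy–Schwarz, replacing $\tilde U$ with $U$ changes the integral by $O(A(n))$. ∎

**Lemma 6.** *If $qn$ is squarefree, then $I_1(qn)\ge I_{\varphi(q)/q}(n)$.*

*Proof.* The map $\zeta\mapsto\zeta^q$ is $\varphi(q)$-to-one from the primitive $qn$-th roots of unity onto the primitive $n$-th roots. Hence
$$\prod_{\xi^q=1}|\Phi_{qn}(\xi z)|=|\Phi_n(z^q)|^{\varphi(q)}.$$
Apply the arithmetic–geometric mean inequality and integrate over $|z|=1$. ∎

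For squarefree $m=q_1\cdots q_l$, with primes $q_1>\dots>q_l$, and real $s\notin\mathbb Z$, put
$$F_m(s)=\log|\Phi_m(e(s/m))|,\qquad F^0_m(s)=-\sum_{\substack{c\in\mathbb Z\\(c,m)=1}}\log^+\frac1{|s-c|},$$
$$B(m)=3\cdot2^l+\sum_{j=1}^l2^j\log q_j .$$
The next lemma is a crude two-sided version of the bound in [3].

**Lemma 7.** $|F_m(s)-F_m^0(s)|\le B(m)$.

*Proof.* For $m=1$, use $2\pi\le 2\sin(\pi s)/(s(1-s))\le8$ on $(0,1)$. Otherwise write $m=qm'$ with $q=q_1$. Then $F_m(s)=F_{m'}(s)-F_{m'}(s/q)$, while
$$F^0_{m'}(s)-F^0_{m'}(s/q)-F^0_m(s)=\sum_{(c,m')=1,\ q\mid c}\Big(\log^+\frac q{|s-c|}-\log^+\frac1{|s-c|}\Big).$$
At most two terms on the right are nonzero, and each lies in $[0,\log q]$. Since $B(m)=2B(m')+2\log q$, induction completes the proof. ∎

Now let $mN$ be squarefree, with $\omega(N)=K$. Define
$$\psi_g(T)=-\sum_{d\mid g}\mu(d)\log^+\frac dT,\qquad G(s)=G_{m,N}(s)=\sum_{\substack{(c,m)=1\\(c,N)>1}}\psi_{(c,N)}(|s-c|).$$
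We have
$$F_{mN}(s)=\sum_{d\mid N}\mu(d)F_m(s/d),\qquad \sum_{d\mid N}\mu(d)F_m^0(s/d)=G(s)+F^0_{mN}(s).$$
So Lemma 7 gives $|F_{mN}-G-F^0_{mN}|\le2^KB(m)$.

For a divisor $g>1$ of $N$, the function $\psi_g$ is constant on $(0,1]$, vanishes on $[g,\infty)$, and is $2^K$-Lipschitz in $\log T$. At each $s$, at most $2^{K+1}$ terms of $G$ are nonzero. Thus $G$ varies by $O_K(1)$ on each unit interval. Also $\frac12\operatorname{dist}(s,\mathbb Z)\le\exp F^0_{mN}(s)\le1$.

Write $\mathbb M$ for the mean of a periodic function on $\mathbb R$. Integrating over unit intervals, we obtain
$$\big|\log I_\theta(mN)-\log\mathbb M(e^{\theta G})\big|\le2^KB(m)+O_K(1)\qquad(0<\theta\le1).\tag{3}$$

## 4. Almost all tuples of primes are generic

The *density* of a periodic subset of $\mathbb R$ is the mean of its indicator function. Let $X$ be large.

**Definition.** Distinct primes $p_1,\dots,p_K$ with product $N$ are *$\varepsilon$-generic* if the following holds for all $1\le L\le2^K$, all divisors $g_1,\dots,g_L$ of $N$, and all $T_1,\dots,T_L\in[1,2N]$. The set of real $s$ for which there are **pairwise distinct** integers $c_1,\dots,c_L$ with $g_j\mid c_j$ and $|s-c_j|\le T_j$ has density at most
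$$X^\varepsilon\prod_{j=1}^L\frac{T_j}{g_j}.\tag{4}$$

A subtuple of an $\varepsilon$-generic tuple is $\varepsilon$-generic.

**Proposition 8.** *Fix $K$ and $\delta,\varepsilon\in(0,1)$. Let $X^\delta\le P_i\le X$, and choose primes $p_i\in(P_i,2P_i]$ uniformly and independently for $1\le i\le K$. Then they are $\varepsilon$-generic with probability $1-o(1)$ as $X\to\infty$, uniformly in the $P_i$.*

We use three standard facts from the geometry of numbers [1]. Let $M$ be a Euclidean lattice of rank $d$, with covolume $\det M$, dual $M^*$ and successive minima $\lambda_j$. The implied constants depend only on $d$, and the zero lattice has covolume $1$.

* **(G1)** $\det M\le\lambda_1\cdots\lambda_d\ll\det M$.
* **(G2)** The number of vectors of norm at most $R$ is $\gg R^d/\det M$. It is $\ll R^d/\det M$ if $\lambda_d\le R$.
* **(G3)** $\lambda_d(M)\lambda_1(M^*)\ll1$.

### 4.1 A zero estimate

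The following is the simplest case of the zero estimates of Masser [14] and Philippon [15]. We include the standard proof. Let $\Sigma(i)$ be the set of sums of $i$ elements of $\Sigma$, with $\Sigma(0)=\{0\}$.

**Lemma 9.** *Let $\Sigma\subset\mathbb C^b$ be finite and contain $0$. Suppose a nonzero polynomial $Q$ of degree at most $D$ vanishes on $\Sigma(b)$. Then there is a proper linear subspace $H$ such that $\Sigma$ meets at most $D^{\,b-\dim H}$ cosets of $H$.*

*Proof.* Let $Z_i=\{z:Q(z+\sigma)=0\text{ for all }\sigma\in\Sigma(i)\}$. Then $\mathbb C^b\ne Z_0\supseteq\dots\supseteq Z_b\ni0$, so $\dim Z_i=\dim Z_{i+1}$ for some $i<b$. Let $Y$ be an irreducible component of $Z_{i+1}$ of this dimension.

The set $Z=\{z:z+Y\subseteq Z_i\}$ contains $\Sigma$ and is defined by polynomials of degree at most $D$. For $z\in Z$, the translate $z+Y$ is one of the finitely many components of $Z_i$. So $Z$ is a finite union of cosets of the stabiliser $H$ of $Y$. This stabiliser is a proper algebraic subgroup of $\mathbb C^b$, hence a proper linear subspace. Intersect $Z$ with a complement of $H$ and apply Bézout's inequality. ∎

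### 4.2 Varying one prime

The next lemma says that the span of the short vectors of a congruence lattice hardly depends on the prime modulus.

**Lemma 10.** *Fix $d,C\ge1$ and $\delta,\eta\in(0,1)$. Suppose that*

* *$\|\cdot\|$ is a Euclidean norm on $\mathbb R^d$ within a factor $X^C$ of the standard norm;*
* *$\Lambda\subseteq\mathbb Z^d$ is a sublattice of index at most $X^C$;*
* *$\pi:\mathbb Z^d\to\mathbb Z^a$ is a surjective linear map with matrix entries bounded by $C$;*
* *$X^\delta\le P\le X$.*

*Put $\Lambda_p=\{u\in\Lambda:\pi u\equiv0\bmod p\}$. Then there is a subspace $W$ such that the following holds for all but a proportion $o(1)$ of the primes $p\in(P,2P]$, uniformly in the data. If $\Lambda_p$ has no successive minimum in $(X^{-\eta},X^\eta)$, then its vectors of norm at most $1$ span $W$.*

*Proof.* Implied constants may depend on $d,C,\delta,\eta$. Put $\kappa=\eta/(2d^2)$. For a rational subspace $U$ let
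$$f(U)=\log\det(\Lambda\cap U)+\dim(\pi U)\log P .$$
Let $f_j$ be the minimum of $f(U)$ over $\dim U=j$, and let $\bar f$ be the greatest convex minorant of $j\mapsto f_j$ on $\{0,\dots,d\}$. Its slopes $\sigma_j=\bar f(j)-\bar f(j-1)$ are nondecreasing and are $O(\log X)$. Their sum is $\log(P^a\det\Lambda)$.

Given $j\ge1$, let $j'$ be the largest index with $\sigma_{j'}=\sigma_j$. Then $\bar f(j')=f(U_j)$ for some rational subspace $U_j$ of dimension $j'$. By convexity,
$$f(U_j)-f(U)\le\sigma_j(\dim U_j-\dim U)\qquad\text{for all rational }U\subseteq U_j .$$

**Claim.** For all but $O(P^{1-\kappa})$ primes $p\in(P,2P]$, the space $U_j$ is spanned by vectors of $\Lambda_p$ of norm $\ll e^{\sigma_j}P^{d\kappa}$.

While proving the claim we use the rescaled norm $|u|=e^{-\sigma_j}\|u\|$, including for covolumes. Put $M=\Lambda\cap U_j$, $M_p=\Lambda_p\cap U_j$ and $b=\dim\pi U_j$. The last inequality becomes
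$$\det(M\cap U)/\det M\ \ge\ P^{\,b-\dim\pi U}\qquad(U\subseteq U_j\text{ rational}).\tag{5}$$

*Step 1: for all but $O(P^{1-\kappa})$ primes, the ball $|u|\le d$ meets a proportion $\gg P^{-d\kappa}$ of the cosets of $M_p$ in $M$.*

This is trivial if $b=0$. Otherwise identify $\pi U_j$ with $\mathbb R^b$ using $b$ suitable coordinates of $\mathbb R^a$. Let
$$\Sigma=\{\pi u:u\in M,\ |u|\le1\}\subset\mathbb Z^b.$$
Its elements have entries of size $X^{O(1)}$.

Let $H\subset\mathbb C^b$ be a proper subspace, and let $U$ be the span of $\{u\in M:|u|\le2,\ \pi u\in H\}$. By (G2), this set has $\ll1/\det(M\cap U)$ elements, while $M$ has $\gg1/\det M$ vectors with $|u|\le1$. Since $\dim\pi U\le\dim H$, (5) shows that $\Sigma$ meets $\gg P^{\,b-\dim H}$ cosets of $H$.

Put $D=\lfloor P^{1-\kappa}\rfloor$ and $h=\binom{D+b}{b}$. For large $X$, Lemma 9 shows that no nonzero polynomial of degree at most $D$ vanishes on $\Sigma(b)$. So there are $h$ points of $\Sigma(b)$ at which the matrix of values of the $h$ monomials of degree at most $D$ has determinant $\Delta\ne0$. This determinant is an integer, and $\log|\Delta|\ll hD\log X$.

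If these points occupy fewer than $h/2$ classes modulo $p$, then the matrix has rank less than $h/2$ modulo $p$, so $p^{\lceil h/2\rceil}\mid\Delta$. Only $O(D)$ primes $p>P$ have this property. For every other $p$, the ball meets at least $h/2\gg P^{b(1-\kappa)}$ cosets, out of at most $(2P)^b$.

*Step 2: for the remaining primes, every nonzero $\xi\in M_p^*$ has $|\xi|\gg P^{-d\kappa}$.*

If $\xi\in M^*$, apply (5) with $U=U_j\cap\xi^\perp$. This gives $|\xi|\ge\det(M\cap U)/\det M\ge1$.

Otherwise $u\mapsto\langle\xi,u\rangle\bmod1$ is a nontrivial character of $M/M_p$. As $pM\subseteq M_p$, it takes each value in $p^{-1}\mathbb Z/\mathbb Z$ on a proportion $1/p$ of the cosets. On the ball $|u|\le d$ it takes at most $2dp|\xi|+1$ values. Step 1 now gives $P^{-d\kappa}\ll2d|\xi|+1/p$. Since $d\kappa\le\frac12$, the assertion follows.

The claim follows from Step 2 and (G3).

Return to the original norm. Discard the primes that are exceptional for some $j$, and the $O(1)$ primes in $(P,2P]$ that divide $[\mathbb Z^d:\Lambda]$. These form a proportion $o(1)$ of all primes in $(P,2P]$. For the others,
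$$\lambda_j(\Lambda_p)\ll e^{\sigma_j}P^{d\kappa}\quad\text{for all }j,\qquad \det\Lambda_p=p^a\det\Lambda\ge e^{\sigma_1+\dots+\sigma_d}.$$
By (G1), it follows that $\lambda_j(\Lambda_p)\gg e^{\sigma_j}X^{-\eta/2}$ for all $j$.

Let $w=\#\{j:\sigma_j\le0\}$ and $W=U_w$, where $U_0=0$. Then $\dim W=w$, and $W$ is spanned by vectors of $\Lambda_p$ of norm $\ll X^{\eta/2}$.

Suppose no minimum lies in $(X^{-\eta},X^\eta)$. Our bounds force $\lambda_j\le X^{-\eta}$ for $j\le w$, and $\lambda_j\ge X^\eta$ for $j>w$. So the vectors of norm at most $1$ and the vectors of norm less than $X^\eta$ span the same $w$-dimensional space. It contains $W$, and hence equals $W$. ∎

### 4.3 Proof of Proposition 8

*Reduction to a lattice count.* Round each $T_j$ up to an integer power of $X^{\varepsilon/(2L)}$. This costs at most $X^{\varepsilon/2}$ in (4) and leaves boundedly many cases. It therefore suffices to prove (4), with $\varepsilon/2$ in place of $\varepsilon$, with probability $1-o(1)$ for one choice of $T_1\le\dots\le T_L$ and of $g_j=\prod_{i\in S_j}p_i$. The case $L=1$ is trivial, so let $d=L-1\ge1$.

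Put $E_i=\{j:i\in S_j\}$ and $a_i=(|E_i|-1)_+$. Identify $\mathbb R^d$ with $\{u\in\mathbb R^L:u_1=0\}$, with norm $\|u\|^2=\sum_j u_j^2/T_j^2$. Let $\pi_i:\mathbb Z^d\to\mathbb Z^{a_i}$ list the differences $u_j-u_{\min E_i}$ for the other $j\in E_i$. This map is surjective. For $\mathbf p=(p_1,\dots,p_K)$ put
$$\Lambda(\mathbf p)=\{u\in\mathbb Z^d:\pi_iu\equiv0\bmod p_i\text{ for all }i\}.$$

Given $s$ and $c_1,\dots,c_L$ as in the definition, the vector $u=(c_j-c_1)_j$ lies in $\Lambda(\mathbf p)$. It has pairwise distinct coordinates, and $\|u\|\le2\sqrt d$. Let $\mathcal N$ be the number of lattice vectors with these two properties.

Each such vector determines $c_1$ modulo $g=\operatorname{lcm}(g_1,\dots,g_L)$. So the density in question is at most $2T_1\mathcal N/g$. For distinct primes, $\prod_j g_j=g\prod_i p_i^{a_i}$. It is thus enough to show that, with probability $1-o(1)$,
$$\mathcal N\ll X^{\varepsilon/4}\,T_2\cdots T_L\Big/\prod_ip_i^{a_i}.\tag{6}$$

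*The short vectors span a fixed space.* Fix a large integer $J$, and put $\eta=\varepsilon/(8Jd)$. The intervals $(X^{(2j-2)\eta},X^{2j\eta})$, $1\le j\le J$, are disjoint. So one of them, say $(RX^{-\eta},RX^\eta)$, contains a successive minimum of $\Lambda(\mathbf p)$ with probability at most $d/J$. For large $X$ we have $R\ge2\sqrt d$ and $R^d\le X^{\varepsilon/4}$.

Let $W(\mathbf p)$ be the span of the vectors of $\Lambda(\mathbf p)$ of norm at most $R$. Fix all primes except $p_i$, and apply Lemma 10 with the norm $\|\cdot\|/R$. It shows that $W(\mathbf p)$ agrees with a function of the other primes, outside an event of probability $d/J+o(1)$. Hence resampling $p_i$ changes $W(\mathbf p)$ with probability at most $2d/J+o(1)$.

Resample the primes one at a time. For independent tuples $\mathbf p,\mathbf p'$ we get
$$\mathbb P\big(W(\mathbf p)\ne W(\mathbf p')\big)\le2Kd/J+o(1).$$
Fixing a suitable $\mathbf p'$ gives a nonrandom space $W$ with $\mathbb P(W(\mathbf p)\ne W)\le2Kd/J+o(1)$.

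The space $W$ is spanned by integer vectors of size $X^{O(1)}$. Their images under $\pi_i$ have a nonzero minor of order $\dim\pi_iW$ and size $X^{O(1)}$. The prime $p_i$ divides this minor with probability $o(1)$. Therefore, with probability at least $1-(2K+1)d/J-o(1)$, all of the following hold:

1. The primes are distinct, and $W(\mathbf p)=W$.
2. No successive minimum of $\Lambda(\mathbf p)$ lies in $(RX^{-\eta},RX^\eta)$.
3. $[\mathbb Z^d\cap W:\Lambda(\mathbf p)\cap W]=\prod_ip_i^{\dim\pi_iW}$.

We show that these conditions imply (6) for large $X$. As $J$ is arbitrary, this will finish the proof.

*Identifying the space.* If $W=\mathbb R^d$, then (6) follows from (G2). If $\mathcal N=0$, there is nothing to prove. In the remaining case $W$ contains a vector with pairwise distinct coordinates, and $1\le w=\dim W<d$. We derive a contradiction.

Let $\ell_j$ be the restriction of the coordinate $u_j$ to $W$, so that $\ell_1=0$. Let $j_1<\dots<j_w$ be the indices $j$ at which $\operatorname{span}(\ell_1,\dots,\ell_j)$ grows. Define the *level* of $j$ to be the least $b\ge0$ with $\ell_j\in\operatorname{span}(\ell_{j_1},\dots,\ell_{j_b})$. The index $1$ has level $0$. For $b\ge1$, the least index of level $b$ is $j_b$.

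Let $W'$ be the space of vectors that vanish on level $0$ and are constant on each level. It has dimension $w$. There are only $w+1<L$ levels, so every vector of $W'$ has two equal coordinates. Thus $W'\ne W$.

The indicator vectors of the levels $1,\dots,w$ form a basis of $\mathbb Z^d\cap W'$. On the other hand, orthogonal projection onto the coordinates $j_1,\dots,j_w$ maps $\mathbb Z^d\cap W$ injectively into $\mathbb Z^w$. Hence
$$\det(\mathbb Z^d\cap W')\ll(T_{j_1}\cdots T_{j_w})^{-1}\le\det(\mathbb Z^d\cap W).$$

If $E_i$ meets exactly $t\ge1$ levels, then $\dim\pi_iW'=t-1$. Forms $\ell_j$ taken from distinct levels are affinely independent, so $\dim\pi_iW\ge t-1$. The index of $\Lambda(\mathbf p)\cap W'$ in $\mathbb Z^d\cap W'$ is at most $\prod_i p_i^{\dim\pi_iW'}$. With condition 3, we conclude that
$$\det(\Lambda(\mathbf p)\cap W')\ll\det(\Lambda(\mathbf p)\cap W)\le\lambda_1\cdots\lambda_w ,$$
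where the $\lambda_j$ are the minima of $\Lambda(\mathbf p)$.

By conditions 1 and 2, we have $\lambda_w\le RX^{-\eta}$, and every lattice vector outside $W$ has norm at least $RX^\eta$. Since $W'\neq W$, (G1) gives
$$\det(\Lambda(\mathbf p)\cap W')\gg\lambda_1\cdots\lambda_{w-1}RX^\eta\ge X^{2\eta}\lambda_1\cdots\lambda_w .$$
This is a contradiction for large $X$. ∎

## 5. The mean value for generic primes

**Proposition 11.** *Fix $K$, $\delta\in(0,1)$ and $0<\varepsilon\le\delta/3$, and let $X$ be large in terms of these. Let $p_1,\dots,p_K\in[X^\delta,2X]$ be $\varepsilon$-generic, with product $N$, and put $\alpha_i=\log p_i/\log X$. Let $m$ be squarefree and coprime to $N$, and let $G=G_{m,N}$.*

(a) *We have $\mathbb M(e^G)\le X^{\Theta(\alpha)+O_K(\varepsilon)}$.*

(b) *If $m^{2^K}\le X^\varepsilon$ and $1-\varepsilon\le\theta\le1$, then $\mathbb M(e^{\theta G})\ge X^{\Theta(\alpha)-O_K(\varepsilon)}$.*

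*Proof.* Put $g_S=\prod_{i\in S}p_i$. Directly from (1),
$$\psi_{g_S}(g_SX^{-r})=(\gamma_S(r)+r)\log X .\tag{7}$$

(a) Given $s$ and $S\neq\emptyset$, there is at most one integer $c_S$ with $(c_S,m)=1$, $(c_S,N)=g_S$ and $|s-c_S|<g_S/2$. If it exists, let $\rho_S$ be the largest multiple of $\varepsilon$ such that
$$T_S:=g_SX^{-\rho_S}\ge\max(1,|s-c_S|).$$
Otherwise put $\rho_S=0$. In both cases $0\le\rho_S\le\alpha(S)$.

Call $(\rho_S)$ the type of $s$. There are $O_{K,\varepsilon}(1)$ types. The integers other than the $c_S$ contribute $O_K(1)$ to $G(s)$. By (7),
$$G(s)=\Big(\sum_S(\gamma_S(\rho_S)+\rho_S)+O_K(\varepsilon)\Big)\log X.\tag{8}$$
The $c_S$ are distinct, so by (4) the points of a given type have density at most $X^{\varepsilon-\sum\rho_S}$. They contribute at most $X^{\sum\gamma_S(\rho_S)+O_K(\varepsilon)}$ to $\mathbb M(e^G)$.

It remains to show that the type of any $s$ is nearly admissible. Let $\mathcal B$ be a nonempty family in its support, with union $Y$. Choose $S_0\in\mathcal B$ with $T_{S_0}$ least. Every point of $s+[-T_{S_0},T_{S_0}]+g_Y\mathbb Z$ satisfies the condition in the definition of genericity for the data $(g_S,2T_S)_{S\in\mathcal B}$. So
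$$X^{-\rho_{S_0}-\alpha(Y\setminus S_0)}=T_{S_0}/g_Y\le2^{|\mathcal B|}X^{\varepsilon-\sum_{S\in\mathcal B}\rho_S}.$$
Thus (2) holds up to an error $2\varepsilon$. Lemma 4(a) gives $\sum_S\gamma_S(\rho_S)\le\Theta(\alpha)+O_K(\varepsilon)$, which proves (a).

(b) Let $(r_S)$ attain $\Theta(\alpha)$. Put
$$\eta=3\varepsilon,\qquad \rho_S=(r_S-\eta)_+,\qquad \rho=\sum_S\rho_S,\qquad \mathcal S=\{S:\rho_S>0\}.$$
For $S\in\mathcal S$ let $T_S=g_SX^{-\rho_S}$, so that $X^\eta\le T_S\le g_S$.

Let $\Omega$ be the set of $s$ such that, for each $S\in\mathcal S$, there is an integer $c_S\equiv1\pmod m$ with $g_S\mid c_S$ and $|s-c_S|\le T_S$. By the Chinese remainder theorem, $\Omega$ is a translate of the Bohr set
$$\{s:\operatorname{dist}(s,mg_S\mathbb Z)\le T_S\text{ for all }S\in\mathcal S\}.$$
By the usual pigeonhole bound for Bohr sets, its density is at least $\prod_{S\in\mathcal S}T_S/(mg_S)\ge X^{-\varepsilon-\rho}$.

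Remove from $\Omega$ all $s$ for which the $c_S$ can be chosen so that one of the following holds.

1. Two of the $c_S$ coincide.
2. The $c_S$ are distinct, and $|s-c_S|\le T_SX^{-\eta}$ for some $S$.
3. The $c_S$ are distinct, and $p_i\mid c_S$ for some $S$ and some $i\notin S$.
4. The $c_S$ are distinct, and a further integer $c$ has $g=(c,N)>1$ and $|s-c|\le gX^{-\eta}$.

Each case has density $\ll_KX^{\varepsilon-\eta-\rho}$. In cases 2–4 this follows directly from (4), using $\eta\le\delta$.

In case 1, partition $\mathcal S$ into blocks according to the value of $c_S$. For a block $\mathcal B$ with union $Y$, take $S_0$ from (2) for the vector $(r_S)$. The common value is divisible by $g_Y$ and lies within $T_{S_0}$ of $s$. By (2),
$$T_{S_0}/g_Y\le X^{-\sum_{S\in\mathcal B}\rho_S-(|\mathcal B|-1)\eta}.$$
Apply (4) with one integer for each block. Some block has at least two members, so we get the stated bound.

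Since $\eta=3\varepsilon$, a set of density at least $\frac12X^{-\varepsilon-\rho}$ remains. On it, each $c_S$ is coprime to $m$, has $(c_S,N)=g_S$, and lies at distance between $T_SX^{-\eta}$ and $T_S$ from $s$. All other integers together contribute $O_K(\eta\log X)$ to $G(s)$. So (8) holds on this set.

Finally, $\theta G=G+O_K(\varepsilon\log X)$ and $\sum_S\gamma_S(\rho_S)=\Theta(\alpha)+O_K(\varepsilon)$. This proves (b). ∎

Keep the hypotheses of Proposition 11. Lemma 5, (3) and part (a) give
$$\log A(mN)\le(\Theta(\alpha)+O_K(\varepsilon))\log X+2^KB(m).\tag{9}$$
Suppose also that $m=m_0m_1$, where $m_0^{2^K}\le X^\varepsilon$ and $\varphi(m_1)/m_1\ge1-\varepsilon$. Apply Lemma 5, then Lemma 6 with $q=m_1$, and then (3) and part (b) for $m_0N$. This gives
$$\log A(mN)\ge(\Theta(\alpha)-O_K(\varepsilon))\log X-2^KB(m_0)-O\big(2^{\omega(mN)}\log\log(mN)\big).\tag{10}$$

## 6. Proofs of the theorems

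### 6.1 Proof of Theorem 3

By homogeneity we may assume that all $\alpha_i<1$. Apply Proposition 8, (9) and (10) with $K=k$, $m=1$ and $\varepsilon$ arbitrarily small. Lemma 4(a) and (c) complete the proof. ∎

We also obtain a tail estimate for $\Theta$. If $\alpha_1\ge\dots\ge\alpha_k>0$ and $1\le K\le k$, then
$$0\le\Theta(\alpha_1,\dots,\alpha_k)-\Theta(\alpha_1,\dots,\alpha_K)\le\sum_{j>K}2^j\alpha_j.\tag{11}$$
The first inequality follows from Lemma 4(b). For the second, scale so that $\alpha_1<1$, and choose $\varepsilon$-generic primes $p_i\in(X^{\alpha_i},2X^{\alpha_i}]$. Bound $A(p_1\cdots p_k)$ below by (10), using all $k$ primes. Bound it above by (9), with $N=p_1\cdots p_K$ and $m=p_{K+1}\cdots p_k$. Here
$$2^KB(m)=\Big(\sum_{j>K}2^j\alpha_j\Big)\log X+O_k(1).$$
Divide by $\log X$, let $X\to\infty$, and then let $\varepsilon\to0$.

For an infinite nonincreasing positive sequence, define $\Theta$ as the increasing limit over its initial segments. Homogeneity, Lemma 4(b) and (11) pass to the limit.

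### 6.2 A random integer

Let $n$ be a uniformly random integer in $[1,X]$. Let $p_1>p_2>\cdots$ be its distinct prime factors, and put $\alpha_j=\log p_j/\log X$, with $\alpha_j=0$ for $j>\omega(n)$. Billingsley's theorem [4] states that, for each fixed $K$, the vector $(\alpha_1,\dots,\alpha_K)$ converges in distribution to $(V_1,\dots,V_K)$.

Fix a large $K$. We discard three sets of integers.

*Large tails.* Let $y=X^{\exp(-0.8j)}$, and let $\nu$ count the prime factors of $n$ in $(y,X]$. Since $\mathbb P(d\mid n)\le1/d$, Mertens' estimate gives
$$\mathbb E\,(5/4)^\nu\le\prod_{y<p\le X}\Big(1+\frac1{4p}\Big)\ll e^{0.2j}.$$
Hence $\mathbb P(\alpha_j>e^{-0.8j})=\mathbb P(\nu\ge j)\ll e^{-0.02j}$. So, outside an event of probability $O(e^{-0.02K})$, we have $\alpha_j\le e^{-0.8j}$ for all $j>K$. For large $X$ this implies
$$\sum_{j>K}2^j\alpha_j\le9(0.9)^K,\qquad2^{\omega(n)}\le(\log X)^{0.9}.\tag{12}$$
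The second bound uses $\alpha_{\omega(n)}\ge\log2/\log X$.

*A small $K$-th prime.* By Billingsley's theorem, there is $\delta=\delta(K)>0$ such that $\alpha_K>\delta$ outside an event of probability at most $1/K+o(1)$.

*Nongeneric primes.* Fix $0<\varepsilon\le\delta/3$. A given tuple occurs as $(p_1,\dots,p_K)$ with probability at most $1/(p_1\cdots p_K)$. Cover $(X^\delta,X]^K$ by dyadic boxes and apply Proposition 8 in each. The probability that $\alpha_K>\delta$ and $(p_1,\dots,p_K)$ is not $\varepsilon$-generic is at most
$$o(1)\cdot\Big(\sum_{X^\delta<p\le2X}\frac1p\Big)^K=o(1).$$

For each remaining $n$, let $N=p_1\cdots p_K$, and let $m$ be the product of its other distinct prime factors. Write $m=m_0m_1$, where $m_0$ consists of the primes at most $\log X$. By (12),
$$\log m_0\ll(\log\log X)^2,\qquad B(m_0)=o(\log X),\qquad \frac{\varphi(m_1)}{m_1}\ge1-\frac{\omega(n)}{\log X}=1-o(1).$$
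Also $2^KB(m)\le(9(0.9)^K+o(1))\log X$, and the last term in (10) is $o(\log X)$. Since $A(n)=A(mN)$, (9) and (10) give
$$\Big|\frac{\log A(n)}{\log X}-\Theta(\alpha_1,\dots,\alpha_K)\Big|\le9(0.9)^K+O_K(\varepsilon)+o(1).\tag{13}$$
This holds outside an event of probability $O(1/K)+o(1)$.

By (11) and (12), $\Theta[n]/\log X$ is within $9(0.9)^K$ of $\Theta(\alpha_1,\dots,\alpha_K)$. Take $K$ large and then $\varepsilon$ small. As $\log n/\log X\to1$ in probability, we obtain
$$\frac{\log A(n)-\Theta[n]}{\log n}\longrightarrow0\quad\text{in probability}.\tag{14}$$

### 6.3 Proof of Theorem 2

We use the standard representation of the Poisson–Dirichlet distribution [10, Ch. 9]. Let $\xi_1>\xi_2>\cdots$ be the points of a Poisson process on $(0,\infty)$ with intensity $e^{-t}\,dt/t$, and put $|\xi|=\sum_j\xi_j$. Then we may take $V_j=\xi_j/|\xi|$, so that $\Theta(V)=\Theta(\xi)/|\xi|$.

*Convergence.* Almost surely, the number of points above $e^{-y}$ is asymptotic to $y$ as $y\to\infty$. So $\xi_j=e^{-(1+o(1))j}$ and $\sum_j2^j\xi_j<\infty$. By (11), $\Theta(V)$ is almost surely finite.

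For fixed $K$, continuity of $\Theta$ and Billingsley's theorem show that $\Theta(\alpha_1,\dots,\alpha_K)$ converges in distribution to $\Theta(V_1,\dots,V_K)$. Letting $K\to\infty$ in (13), we find that $\log A(n)/\log n$ converges in distribution to $\Theta(V)$.

*No atoms.* Fix $u\ge0$, and choose $k$ with $\theta_k>uk$. By continuity and homogeneity, there is $\eta>0$ such that $\Theta(\beta)>u\sum_i\beta_i$ whenever $\beta_1,\dots,\beta_k$ lie in an interval of the form $[t,(1+\eta)t]$. By Lemma 4(b), adding such a cluster of $k$ points to $\xi$ strictly increases $\Theta(\xi)-u|\xi|$.

Choose infinitely many disjoint intervals in $(0,1)$, each contained in an interval of that form, and all with the same positive intensity. Generate the process in each from a Poisson count and an independent sequence of potential locations. Call an interval *usable* if its count is $0$ or $k$. Almost surely, infinitely many intervals are usable.

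Condition on which intervals are usable, on all potential locations, and on the process outside the first $M$ usable intervals. What remains is $M$ independent choices between "empty" and "full". Each is full with the same probability $q\in(0,1)$, which does not depend on $M$.

The outcomes with $\Theta(\xi)=u|\xi|$ form an antichain in $\{0,1\}^M$. By the Lubell–Yamamoto–Meshalkin inequality, their total probability is at most
$$\max_j\binom Mjq^j(1-q)^{M-j},$$
which tends to $0$ as $M\to\infty$. Hence $\mathbb P(\Theta(V)=u)=0$.

It follows that $\mathcal D$ is continuous, that $\mathcal D(0)=0$, and that the natural density in Theorem 2 exists for every $u$.

*Full support.* Fix $v>0$, and choose $K$ with $\theta_K/K>v$. Consider $\Theta$ on the connected set of positive vectors in $\mathbb R^K$ with sum $1$. It exceeds $v$ at the centre. By (11) and Lemma 4(c), it tends to $0$ at $(1,0,\dots,0)$. So $\Theta(\beta)=v$ for some $\beta$ in this set.

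Let $\eta>0$ be small, and let $\xi_1'>\xi_2'>\cdots$ be the points of the process below $t$. As $t\to0$, the sum $\sum_j2^{K+j}\xi_j'$ tends to $0$ almost surely. Fix $t<\frac12\min_i\beta_i$ so small that this sum is less than $\eta$ with positive probability.

Independently, with positive probability there are exactly $K$ points above $t$, lying within $\eta$ of the respective entries of $\beta$. When both events occur, (11) and Lemma 4(a) give $\Theta(V)=v+O_K(\eta)$. So every neighbourhood of $v$ has positive probability, and $\mathcal D$ is strictly increasing. ∎

### 6.4 Proof of Theorem 1

By (14) and Theorem 2, $\Theta[n]/\log n$ also has limiting distribution function $\mathcal D$, which has no mass at $0$. So (14) implies that $\log A(n)/\Theta[n]\to1$ in probability. The usual diagonal argument turns these two statements of convergence in probability into convergence along a set of density one. ∎
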